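\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Cer}{\operatorname{Cer}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Vf}{V_{\mathrm{f}}}
\newcommand{\Vell}{V_{\mathrm{ell}}}
\newcommand{\Vend}{V_{\mathrm{end}}}

\title{Degenerate Ceresa normal functions, and uniform boundedness of torsion Ceresa cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the order of a torsion Ceresa cycle of a curve over a number field is bounded in terms of the genus of the curve and the degree of the field. The main step is a description of the Ceresa normal function over the subvarieties of moduli space on which it fails to have maximal rank.
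\end{abstract}

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\ge 3$ over $\bar\Q$, with jacobian $J$ and canonical class $K$. Choose a divisor class $o$ with $(2g-2)o=K$, and embed $C$ in $J$ by $x\mapsto x-o$. We obtain two homologically trivial cycles: the Ceresa cycle
\[
\Cer(C,o)=[C]-[-1]_*[C]\in \CH_1(J),
\]
and the modified diagonal $\Delta(C,o)\in\CH_1(C^3)$ of Gross and Schoen. One is torsion if and only if the other is \cite[Theorem 1.5.5]{Zha10}.

Laga and Shnidman showed that the orders of torsion Ceresa cycles are unbounded already in genus $3$ \cite{LS23}. They later showed that for Picard curves $y^3=x^4+ax^2+bx+c$ the order is bounded in terms of the degree of a field of definition \cite{LS24}. The same assertion for arbitrary curves is the analogue for the Ceresa cycle of the uniform boundedness conjecture for abelian varieties. We prove it in every genus.

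\begin{theorem}\label{thm:main}
For all $g\ge3$ and $d\ge1$ there is an integer $B(g,d)$ with the following property. If $C$ has genus $g$ and can be defined over a number field of degree at most $d$, then each of $\Cer(C,o)$ and $\Delta(C,o)$ has either infinite order or order at most $B(g,d)$.
\end{theorem}

The theorem is unconditional, but we do not obtain an explicit value for $B(g,d)$. It implies a specialisation theorem over bases of any dimension.

\begin{corollary}\label{cor:spec}
Let $S$ be a smooth geometrically connected variety over a number field, carrying a family of smooth curves of genus $g\ge 3$ whose primitive Ceresa normal function is not torsion. Then for each $d$, the points of $S$ of degree at most $d$ whose fibre has torsion Ceresa cycle are not Zariski dense.
\end{corollary}

The closest general result is the Northcott theorem of Gao and Zhang \cite{GZ24}. It gives Theorem \ref{thm:main} away from the closed subset of moduli space along which the Ceresa normal function is degenerate. That subset contains every positive-dimensional family with torsion Ceresa cycle, and its components have not been classified. It contains the Picard curves, the families of \cite{QZ} in genus $4$ and $5$, and a surface in genus $3$ with generic Hodge group $\mathrm{Sp}_6$ \cite{Two26}.

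On such a component the normal function might be a section of a degenerating abelian scheme of large dimension, and for those uniform boundedness is open. In Section \ref{sec:geom} we show that this does not happen. The normal function is made up of sections of elliptic schemes and of a part with no monodromy at infinity. In Section \ref{sec:arith} we control the former by Merel's theorem \cite{Mer96}. For the latter we adapt to local systems an argument by reduction over a proper base, given for group schemes by Holmes \cite[\S3]{Hol16}. Some examples are collected in \S\ref{sec:examples}.

\section{Degenerate normal functions split into two simple parts}\label{sec:geom}

We first fix notation. Let $\M$ be a connected component, over $\bar\Q\subset\C$, of the fine moduli space of pairs $(C,o)$ with a level $3$ structure. Over $\M$ we have the variation of Hodge structure $H=H^1(C,\Q)$, with its form $Q(a,b)=\int_C a\wedge b$ and its Hodge bundle $W=H^0(K)$. A tangent vector $\xi\in H^1(C,T_C)$ gives the Higgs field $\theta=\theta_\xi\colon W\to\bar W$ and the symmetric form $q_\xi(a,b)=Q(a,\theta b)$ on $W$. We always write
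\[
Z=\ker\theta_\xi\subseteq W .
\]
If $C$ is not hyperelliptic then $\operatorname{Sym}^2W\to H^0(2K)$ is surjective by Max Noether's theorem, so $q_\xi$ determines $\xi$.

Let $V$ be the space of alternating trilinear forms on $H$ modulo $H^*\wedge Q$, twisted to have weight $-1$. The Ceresa cycle defines a normal function $\nu$ with values in $V_\R/V_\Z$, which does not depend on the base point. Locally $\nu$ lifts to a real analytic map $\beta$ to the fixed vector space $V_\R$, and we put $d\nu(\xi)=\frac12\partial_\xi\beta\in V^{-1,0}$. We call $\nu$ \emph{locally constant} on a subset if $\beta$ is. The \emph{rank} $r(\nu)$ over a variety mapping to $\M$ is the generic rank of $d\nu$ there. A subvariation of $V$ has \emph{level one} if its only Hodge types are $(-1,0)$ and $(0,-1)$.

An alternating map $\alpha\colon W\times W\to W$ defines the form $(a,b,\eta)\mapsto Q(\alpha(a,b),\eta)$ on $W\times W\times\bar W$. This identifies $V^{-1,0}$ with the space of such $\alpha$, modulo the maps
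\[
\alpha_c(a,b)=c(a)b-c(b)a,\qquad c\in W^*.
\]
A \emph{derivative along $\xi$} is any $\alpha$ whose class lies in $d\nu(\xi)+\theta_\xi(V^{0,-1})$. Differentiating a holomorphic lift of $\nu$ modulo $F^0$, and halving, produces derivatives which vary holomorphically with $\xi$.

The next lemma is our main tool. Its proof follows that of Theorem \ref{thm:structure}.

\begin{lemma}\label{lem:key}
Let $X$ be a family of non-hyperelliptic curves over a disc with coordinate $t$, whose Kodaira--Spencer class $\xi$ is nowhere zero. Suppose that on a fibre $C$ we have $\dim Z\ge2$, and that there are a derivative $\alpha$ and a subspace $0\ne Z_0\subseteq Z$ with
\[
\alpha(Z_0,Z_0)=0,\qquad \alpha(W,Z_0)\subseteq Z_0 .
\]
Then there are $c\in W^*$ vanishing on $Z_0$, an effective divisor $D\neq0$, and a linear map $x\mapsto h_x$ from $Z$ to $H^0(\mathcal O_D)$, such that the following hold for $\alpha'=\alpha-\alpha_c$ and $x\in Z$.
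\begin{enumerate}[label=(\roman*)]
\item We have $\alpha'(Z,Z)=0$ and $Z=H^0(K-D)$. For $0\le D'\le D$, the function $h_x$ vanishes on $D'$ if and only if $x\in H^0(K-D-D')$.
\item If $\alpha'(x,\cdot)$ acts on $W/Z$ as a scalar $\lambda$, then $h_x=2\lambda$. Moreover $Z_0\subseteq H^0(K-2D)\subsetneq Z$.
\item If $\dim Z/Z_0=1$, then either $2D\sim K$ and $\dim Z=2$, or $W/Z=H^0(K|_D)$. In the second case, if $\alpha'(x,\cdot)$ is self-adjoint for $q_\xi$, it acts on $W/Z$ as multiplication by $h_x/2$.
\end{enumerate}
Suppose that the hypotheses hold on every fibre. Then over some smaller disc $Z$ is a holomorphic bundle, $D=\sum m_p\,p$ is a sum of disjoint sections, and the following hold.
\begin{enumerate}[label=(\roman*),start=4]
\item If a holomorphic section $y$ of $Z$ has order $k>m_p$ along $p$, then its Gauss--Manin derivative $\nabla_t y\in W$ has order exactly $k-m_p-1$ along $p$.
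\item The flat sections $x$ of $Z$ lift to closed holomorphic $1$-forms $\tilde x$ on $X$, any two of which have wedge product zero, and $\tilde x=h_x(p)\,dt$ at each point $p$ of $D$. If $x\ne0$ then $h_x$ is a unit for general $t$. In particular $x\notin Z_0$ for general $t$.
\end{enumerate}
\end{lemma}

Taking $Z_0=Z$ in (ii), we find that on a non-hyperelliptic curve
\begin{equation}\label{eq:corank}
\xi\ne0\ \text{ and }\ d\nu(\xi)\in\theta_\xi(V^{0,-1})\quad\Longrightarrow\quad \dim Z\le1 .
\end{equation}

Now let $S$ be a smooth connected quasi-projective complex variety mapping to $\M$. Because of the level structure, the local monodromies around the boundary of a normal crossings compactification are unipotent. Let $\Vf\subseteq V$ be the largest subvariation over $S$ on which they are all trivial. For $u\in H^*$ and a self-adjoint endomorphism $e$ of $H$, write $u\wedge e$ for the class of $u\wedge Q(e\,\cdot,\cdot)$. Let $\Vell\subseteq V$ be the span of the $u\wedge e$, where $u\in H_1(E,\Q)$ for an elliptic subscheme $E$ of the jacobian over $S$, and $e$ is a Rosati-symmetric endomorphism of the jacobian over $S$.

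\begin{theorem}\label{thm:structure}
Suppose that $S\to\M$ is generically finite onto its image, and that the algebraic monodromy group $G$ of $H$ over $S$ is connected. If $r(\nu)<\dim S$, then $\nu$ is torsion modulo $\Vf+\Vell$.
\end{theorem}

\begin{proof}
On the hyperelliptic locus $\nu$ is torsion, so we assume that the general fibre is not hyperelliptic.

\medskip\noindent\textbf{Step 1:} Fibres of the period map.

Let $\mathbf G$ be the generic Mumford--Tate group of the extension of $\Q$ by $V$ given by $\nu$. Its unipotent radical $U$ is the smallest subvariation of $V$ modulo which $\nu$ is torsion. For a normal subgroup $N$ of $\mathbf G$, let $\varphi_N$ be the period map for $\mathbf G/N$. The rank formula of Gao and Zhang \cite{GZ24,GZ26} states that
\[
r(\nu)=\min_N\left(\dim\varphi_N(S)+\tfrac12\dim (U\cap N)\right).
\]
Fix an $N$ attaining the minimum and put $U'=U\cap N$. Let $F$ be the germ of a fibre of $\varphi_N$ at a general point, so that $F$ is a submanifold of the non-hyperelliptic locus. Then:
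\begin{enumerate}[label=(\alph*)]
\item $\nu$ is locally constant modulo $U'$ on $F$;
\item $\theta_\xi$ kills $U/U'$ for every $\xi$ tangent to $F$;
\item $\dim F>\frac12\dim U'$, and $U'$ has level one.
\end{enumerate}
Indeed, $F$ maps into an orbit of $N(\R)^+$. The coordinate $\beta$ records the real lift of $1$ fixed by the weight cocharacter. That cocharacter splits $\operatorname{Lie}N_\R$ into $U'_\R$ and a part killing this lift, which gives (a). We have (b) because $[N,U]\subseteq U'$. The inequality in (c) restates $r(\nu)<\dim S$. Finally, $d\nu$ has rank at least $r(\nu)-\operatorname{codim}F=\frac12\dim U'$ on the tangent space of $F$, where it takes values in $U'^{-1,0}$. So $U'$ has level one.

By (a) and (c) there is a vector $\xi_0\neq0$ tangent to $F$ with $d\nu(\xi_0)=0$. By \eqref{eq:corank},
\begin{equation}\label{eq:xi0}
\dim\ker\theta_{\xi_0}\le1 .
\end{equation}

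\medskip\noindent\textbf{Step 2:} The monodromy representation.

We use the following standard facts \cite{And92,Del79}. The group $G$ is semisimple and normal in the generic Mumford--Tate group of $H$. The simple factors $\g_i$ of its complexified Lie algebra are defined over $\R$, and $\p_i=\g_i^{-1,1}$ is non-zero exactly when $\g_i$ is non-compact. We have $\theta_\xi\in\bigoplus\p_i$ for $\xi$ tangent to $S$. Every $\Q$-simple factor contains a non-compact $\g_i$.

The part of $H_\R$ fixed by all non-compact factors is a Hodge substructure killed by $\theta_{\xi_0}$. By \eqref{eq:xi0} it has rank at most $2$, and so it equals $H_\R^G$. Each remaining isotypic component of $H_\C$ is a product $H_R=R\otimes M_R$, with $R=R^{1,0}\oplus R^{0,1}$ irreducible and both summands non-zero. Thus $W$ is the direct sum of $W\cap H_\C^G$ and the spaces $R^{1,0}\otimes M_R$. We call these summands \emph{blocks}. The Higgs field acts through maps $\theta_R\colon R^{1,0}\to R^{0,1}$.

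Let $\mathcal A$ be the space of self-adjoint $G$-endomorphisms of $H_\C$. They act through the $M_R$, and by scalars on $H_\C^G$. Hence they preserve the Hodge decomposition, and $\mathcal A$ is spanned by symmetric endomorphisms of the jacobian over $S$. Let $\Vend\subseteq V$ be the subvariation spanned by all $u\wedge e$ with $e\in\mathcal A$.

Call a $\Q$-simple factor $\h$ of $\operatorname{Lie}G$ \emph{isotropic} if it contains a non-zero nilpotent element. All $\g_i\subseteq\h_\C$ are then non-compact. Let $V_1\subseteq V$ be an irreducible subvariation of level one on which such an $\h$ acts non-trivially, so that $V_1^{\h}=0$. If $\h$ acts non-trivially on an irreducible constituent of $H_\C$ or $V_{1,\C}$, then only one of the $\g_i$ acts on that constituent. Otherwise two non-compact factors would act on one of its Galois conjugates, giving at least three Hodge types.

Fix $\g_i\subseteq\h_\C$. Let $V_{1,i}$ be the sum of the constituents of $V_{1,\C}$ on which it acts, and put $n_i=\frac12\dim V_{1,i}$. One of the following holds.
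\begin{enumerate}[label=(\Alph*)]
\item $\g_i$ is $\mathfrak{sp}_{2r}$ with $r\ge1$, or $\mathfrak{sl}_r$ or $\mathfrak{so}_{2r}$ with $r\ge5$, and its non-trivial constituents in $H_\C$ and $V_{1,\C}$ are standard or dual to standard.
\item $\dim\p_i<n_i$.
\item $\g_i$ has real form $\mathfrak{su}(2,2)$, and $V_{1,i}$ is the sum of the standard representation and its dual.
\end{enumerate}
To see this, we use Satake's list of the representations with two Hodge types (see \cite[1.3.9]{Del79}). Besides (A) it has three entries. As $V_{1,i}$ is symplectic, each of its constituents $R$ satisfies $n_i\ge\frac12\dim R$, and $n_i\geq\dim R$ if $R$ is not symplectic.
\begin{itemize}
\item For $\mathfrak{su}(2,2)$ only the standard representation and its dual occur, and $\dim\p_i=4$. This gives (B) or (C).
\item For $\mathfrak{su}(r-1,1)$ with $r\ge3$ the exterior powers occur, and $\dim\p_i=r-1$. A symplectic one is a middle power with $r\ge6$. So $n_i\ge r$.
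\item For $\mathfrak{so}(2,r-2)$ with $r\ge7$ the (half-)spin representations occur, and $\dim\p_i=r-2$. Here $n_i\ge8$ for $r=7,8$, and $n_i\ge16$ for $r=9,10$, and $n_i\ge2^{\lfloor (r-3)/2\rfloor}>r-2$ for $r\ge11$.
\end{itemize}
In case (A), all invariants of tensors of degree at most four are sums of products of pairings, by the first fundamental theorem of invariant theory. Applying this to the embedding of a constituent of $V_{1,i}$ in $\bigwedge^3H_\C^*$ shows that $V_1$ meets $\Vend$. So \emph{in case (A) we have $V_1\subseteq\Vend$.}

\medskip\noindent\textbf{Step 3:} Reduction to a claim.

Write $U=U'\oplus U''$ as a variation. Let $V_1$ be an irreducible summand of $U'$ or $U''$ which is not contained in $\Vf$. We must show that $V_1\subseteq\Vell$. The logarithm of a local monodromy shows that some isotropic factor $\h$ acts non-trivially on $V_1$. Write $H=H'\oplus H''$, where $H''=H^{\h}$ and $H'$ is its orthogonal complement. By Step 2 only $\h$ acts on $H'$.

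It suffices to show that $V_1$ has level one and that $\h\cong\mathfrak{sl}_2(\Q)$. For then $H'$ is, up to isogeny, the cohomology of a power of an elliptic scheme, and by case (A) the variation $V_1$ lies in the span of the $u\wedge e$ with $u\in H'^*$.

Suppose $V_1\subseteq U''$. By (b), $\theta_{\xi_0}$ kills $V_1$, so its component in $\h_\C$ is zero. By \eqref{eq:xi0}, $H'$ has rank $2$, so $\h\cong\mathfrak{sl}_2(\Q)$. Moreover $\theta_{\xi_0}$ is injective on $W\cap H''_\C$. It is therefore injective on the part of type $(1,-2)$ of $H'^*\otimes\bigwedge^2H''^*$, and this variation contains a copy of $V_1$. So $V_1$ has level one. It remains to prove the following.

\smallskip\noindent\textbf{Claim:} \emph{If $V_1\subseteq U'$, then $\h\cong\mathfrak{sl}_2(\Q)$.}\smallskip

Fixing the value of $\beta$ modulo $V_1$ imposes $\frac12\dim(U'/V_1)$ holomorphic equations on $F$. So there is a submanifold $F_1\subseteq F$ of dimension greater than $\frac12\dim V_1$, on which $\nu$ has a holomorphic lift that is constant modulo $V_1$. This lift gives a holomorphic bundle map $\xi\mapsto[\alpha_\xi]$ from $TF_1$ to $V_1^{-1,0}$, with $\alpha_\xi$ a derivative along $\xi$. For a $G$-submodule $V'\subseteq V_{1,\C}$, put
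\[
n=\dim V'^{-1,0},\qquad T(V')=\{\xi:[\alpha_\xi]\in V'^{-1,0}\}.
\]
Then $\dim T(V')\ge n+1$ at every point. Consequently:
\begin{itemize}
\item[$(\ast)$] Closed conical conditions on $(\theta_\xi,[\alpha_\xi])$ whose codimensions add up to at most $n$ are satisfied by some $\xi\ne0$ in $T(V')$.
\end{itemize}
Our conditions will be rank conditions on holomorphic bundle maps. Their solutions form a closed analytic subset of $\mathbb P(TF_1)$ surjecting onto $F_1$, and this has a holomorphic section over some open set. So we may take $\xi$ to be a holomorphic vector field, and apply all of Lemma \ref{lem:key} at a general point of an integral curve.

\medskip\noindent\textbf{Step 4:} $V_1$ lies in $\Vend$.

Suppose not. Then $V_1\cap\Vend=0$, and we are in case (B) or (C). Let $T_0$ be the kernel of $T(V_{1,i})\to\p_i$.

First assume that $\dim T_0\ge2$, which is automatic in case (B). Let $H_+$ be the sum of $H_\C^G$ and the constituents of $H_\C$ on which $\g_i$ acts. Let $H_-$ be its orthogonal complement, and $W_\pm=W\cap H_\pm$. For $\xi\in T_0$ we have $W_+\subseteq Z$, so $W_-\ne0$. Choose $\xi\ne0$ in $T_0$ such that $q_\xi$ is degenerate on $W_-$, and put $Z_0=Z\cap W_-$. The factors other than $\g_i$ fix $V_{1,i}$ and $H_+$, and together they have no invariants in $H_-$. We may therefore take
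\[
\alpha_\xi\in\textstyle\bigwedge^3H_+^*\ \oplus\ H_+^*\otimes(\bigwedge^2H_-^*)^G .
\]
Then Lemma \ref{lem:key} applies, and by (i) we have $\alpha_\xi=\alpha_c$ on $W_+\times W_+$. So the first component of $\alpha_\xi$ is $c|_{W_+}\wedge Q|_{H_+}$. Both components thus lie in $\Vend$, and $[\alpha_\xi]=0$. This contradicts \eqref{eq:corank}.

Now assume that $\dim T_0\le1$, so that we are in case (C). Here $\p_i$ is a space of $2\times2$ matrices. The pairs $(m,v)$ with $m$ of rank one and $v\in m(V_{1,i}^{0,-1})$ form a cone of dimension $5$ in the $8$-dimensional space $\p_i\oplus V_{1,i}^{-1,0}$. Taking its closure adds only points with $m=0$. The preimage of the closure in $T(V_{1,i})$ has dimension at least $2$, so contains some $\xi\notin T_0$. For this $\xi$ we have $d\nu(\xi)\in\theta_\xi(V^{0,-1})$. But $Z$ meets the blocks of both the standard representation and its dual, again contradicting \eqref{eq:corank}.

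\medskip\noindent\textbf{Step 5:} The constituents of $V_{1,\C}$ have dimension two.

By Step 4, an irreducible $G$-submodule $V'\subseteq V_{1,\C}$ is isomorphic to $R^*$ for some $R$ occurring in $H_\C$. For $\xi\in T(V')$ we can write
\begin{equation}\label{eq:Phi}
\alpha_\xi(a,b)=\Phi(a)b-\Phi(b)a,\qquad \Phi\colon W\to\mathcal A .
\end{equation}
Here $\Phi(z\otimes w)=u(z)e_w$ on the block $R^{1,0}\otimes M_R$, and $\Phi=0$ on the other blocks. The functional $u\in(R^{1,0})^*$ depends linearly on $\xi$. The map $w\mapsto e_w$ from $M_R$ to $\mathcal A$ is linear and independent of $\xi$, and we are free to alter it by scalars. Some $e_w$ is not a scalar, since $V'\neq0$. If Lemma \ref{lem:key} applies to \eqref{eq:Phi} and $\Phi(Z_0)=0$, then (i) and (ii) give:
\begin{equation}\label{eq:scalar}
Z\ne Z_0,\ \text{ and }\ \Phi(x)\text{ acts on $Z_0$ as the scalar $c(x)$ for all $x\in Z$.}
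\end{equation}

Put $n=\dim R^{1,0}$ and $n'=\dim R^{0,1}$. Replacing $V'$ by its complex conjugate if necessary, we have $n\ge n'$. Suppose that $n\ge2$. Let $Z_0$ be the sum of $(\ker\theta_R\cap\ker u)\otimes M_R$ and the intersections of $Z$ with the other blocks. It is stable under $\mathcal A$, and $\Phi(Z_0)=0$. No $e_w$ can be non-scalar on $Z_0$ when $\xi\neq0$. For if one were, then $\dim Z_0\ge2$, and \eqref{eq:scalar} would give $z\in\ker\theta_R$ with $u(z)\ne0$. Then $x=z\otimes w$ would violate \eqref{eq:scalar}.

Fix a non-scalar $e_w$. To make it non-scalar on $Z_0$, it is enough to make $Z_0$ meet one or two suitable blocks. Since $e_w$ is self-adjoint, any of these may be replaced by the block of the dual representation. So we may use only blocks of representations $P$ with $\dim P^{1,0}\ge\dim P^{0,1}$, and the block $W\cap H^G_\C$. For such a block other than that of $R$, the condition has codimension at most $1$. For the block of $R$ it has codimension $\max(0,n'-n+2)$, which exceeds $1$ only if $n=n'$. In that case we use $R^*$ instead, unless $R$ is self-dual. The total codimension is thus at most $3$. It is at most $2$ unless $R$ is self-dual and $e_w$ is a scalar on each of $H_R$ and $H_R^\perp$.

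By $(\ast)$, the only possibility left is that $n=2$, that $R$ is self-dual, and that after altering by scalars $e_w=\lambda(w)\pi$ for all $w$. Here $\pi\neq1$ is the projector onto $H_R$, and $\lambda\in M_R^*$. The case $\dim M_R=1$ is excluded by Lemma \ref{lem:four} below. If $\dim M_R\ge2$, use $(\ast)$ to make $Z$ meet both $H_R$ and $H_R^\perp$, and redefine $Z_0=Z\cap\ker\Phi$. This space is stable under $\pi$. It contains $\ker\theta_R\otimes\ker\lambda$ and $Z\cap H_R^\perp$, so $\pi$ is not a scalar on it. The two assertions of \eqref{eq:scalar} now contradict each other. Hence $n=n'=1$.

\medskip\noindent\textbf{Step 6:} End of the proof of the claim.

By Step 5, $\h_\C$ is a product of copies of $\mathfrak{sl}_2$. As $\h$ is isotropic, it is enough to show that there is only one copy. Otherwise let $R_1,R_2$ be the standard representations of two of them. They have the same multiplicity in $H_\C$. Take $V'\cong R_1^*\oplus R_2^*$, so that $n=2$. Then \eqref{eq:Phi} holds, with $\Phi$ a sum of two terms of the kind described there, involving functionals $u_1,u_2$ on lines.

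If the multiplicity is at least $2$, use $(\ast)$ to arrange $\theta_{R_1}=0$ and $u_1=0$. Lemma \ref{lem:key} applies with $Z_0$ the block of $R_1$. But a block killed by $\theta$ along a curve is flat along that curve, and this contradicts (v).

So the two blocks are lines $\C x_1$ and $\C x_2$, and $\Phi(x_j)=u_j(x_j)e_j$ for fixed $e_j\in\mathcal A$. Put $H_A=H_{R_1}\oplus H_{R_2}$ and $H_B=H_A^\perp$. If $e_1$ and $e_2$ are both scalars on $H_B$, we may take these scalars to be zero. Then $\alpha_\xi\in\bigwedge^3H_A^*=H_A^*\wedge Q|_{H_A}$, which is excluded by Lemma \ref{lem:four}.

So suppose that $e_1$ is not a scalar on $H_B$. As in Step 5, conditions of total codimension at most $2$ make it non-scalar on $Z_0=Z\cap H_B$. If $x_1\in Z$, then \eqref{eq:scalar} forces $u_1=0$. We could then add the flat line $\C x_1$ to $Z_0$, contradicting (v). Hence $Z=Z_0\oplus\C x_2$, of dimension at least $3$, and the line $\C x_2$ is flat. By (iii) and (v), the operator $\Phi(x_2)-c(x_2)\in\mathcal A$ is invertible on $W/Z$. It kills $Z_0$, and so kills every block meeting $Z_0$. These blocks therefore lie in $Z_0$ and are flat, contradicting (v). This proves the claim and the theorem.
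\end{proof}

We turn to the two lemmas used above. In the next proof, the formula for $d\nu$ is a version of Harris's variation of the harmonic volume \cite{Har83}. Identity \eqref{eq:adjoint} and the passage to a line subbundle come from the adjoint method of Collino and Pirola \cite{CP95}. The further input is the quadratic identity \eqref{eq:quadratic}.

\begin{proof}[Proof of Lemma \ref{lem:key}]
The bundle $\Omega=\Omega^1_X|_C$ is an extension of $K$ by $\mathcal O\,dt$, which is non-split since $\xi\neq0$. Let $Y$ be a $C^\infty$ lift of $\partial_t$ along $C$, of type $(1,0)$. Then $\mu=\bar\partial Y$ represents $\xi$, and $q_\xi(a,b)=\int a\wedge\mu b$. We first construct $C^\infty$ sections $s_a$ of $\Omega$ lifting the $a\in W$, linear in $a$ and holomorphic for $a\in Z$, such that with $h_a=s_a(Y)$ we have
\begin{align}
s_x\wedge s_y&=dt\wedge\alpha(x,y) &&(x,y\in Z),\label{eq:adjoint}\\
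2\int_C h_x\,a\wedge\mu b&=q_\xi(\alpha(x,a),b)+q_\xi(\alpha(x,b),a) &&(x\in Z,\ a,b\in W).\label{eq:quadratic}
\end{align}

Trivialise the relative jacobian as a family of real tori. Each $a\in H_\C$ then gives a closed invariant $1$-form on its total space. Pull this back to $X$ by an Abel--Jacobi map, and let $s_a$ be its value along $C$. Write the coordinates on the jacobian as $\zeta=\sigma+\tau(t)\rho$, with $\sigma,\rho$ real and $\tau$ the period matrix. For $a=d\zeta_j$ we find $s_a=d\zeta_j-\sum_k\tau_{jk}'\rho_k\,dt$. So $s_a$ has type $(1,0)$ for $a\in W$, and $h_a=0$ for $a\in\bar W$. Since the $d\rho_k$ are harmonic on $C$, we also get
\[
\bar\partial s_a=-\theta a\otimes dt,\qquad \bar\partial h_a=\mu a-\theta a\qquad(a\in W).
\]
The coordinate $\beta$ is given by integrating invariant $3$-forms over a chain bounded by the Ceresa cycle. By Stokes' theorem, $d\nu(\xi)$ is represented by the $\alpha$ for which
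\[
Q(\alpha(a,b),\eta)=\int_C(h_ab-h_ba)\wedge\eta\qquad(\eta\in\bar W).
\]
For $x,y\in Z$ the form $h_xy-h_yx$ is holomorphic, which gives \eqref{eq:adjoint} for this $\alpha$. Next, for $a,b,b'\in W$ put
\[
I(a;b,b')=\int_C a\wedge\bigl(h_b(\mu b'-\theta b')+h_{b'}(\mu b-\theta b)\bigr)=\int_C a\wedge\bar\partial(h_bh_{b'})=0 .
\]
The form $a\wedge\mu b$ is symmetric in $a,b$, and $\theta x=0$. So the relation $I(a;b,x)+I(b;a,x)-I(x;a,b)=0$ reads
\[
2\int_C h_x\,a\wedge\mu b=\int_C(h_xa-h_ax)\wedge\theta b+\int_C(h_xb-h_bx)\wedge\theta a ,
\]
which is \eqref{eq:quadratic}.

The identities persist for every derivative. Subtracting $\alpha_c$ from $\alpha$ corresponds to replacing $s_a$ by $s_a-c(a)\,dt$. If $\gamma$ is a trilinear form of type $(0,-1)$, then $\theta\gamma$ vanishes on $Z\times Z\times\bar W$, and $(\theta\gamma)(x,a,\theta b)=-\gamma(x,\theta a,\theta b)$ is alternating in $a,b$. So adding $\theta\gamma$ changes neither right-hand side.

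(i) By \eqref{eq:adjoint}, the $s_y$ with $y\in Z_0$ lie in a line subbundle $L\subset\Omega$. It projects isomorphically onto $K(-D)$ for some effective $D$, and $D\ne0$ as $\Omega$ is non-split. For $x\in Z$, write $s_x$ as the sum of $\phi\,dt$ and a meromorphic section of $L$. Then $\alpha(x,y)=\phi y$ for $y\in Z_0$. So multiplication by the meromorphic function $\phi$ preserves $Z_0$, and $\phi$ is a constant $c(x)$. Extend $c$ linearly to $W$, and replace $\alpha$ by $\alpha'$ and $s_a$ by $s_a-c(a)\,dt$. Now $s_x\in H^0(L)$ for all $x\in Z$, so $\alpha'(Z,Z)=0$ and $Z\subseteq H^0(K-D)$.

Choose $Y$ holomorphic near $D$. Write $Y=Y_L+v$, where $Y_L$ is the meromorphic lift of $\partial_t$ annihilated by $L$. The vector field $v$ on $C$ is smooth off $D$, and meromorphic near $D$ with polar divisor $D$. We have $\bar\partial v=\mu$ off $D$, and $h_x=x(v)$ for $x\in Z$. We restrict $h_x$ to $D$ to get the map in the statement, and the criterion for its vanishing on $D'$ is clear. Also $\bar\partial(h_xv)=2h_x\mu$. By Stokes' theorem and \eqref{eq:quadratic}, for a universal constant $\kappa\ne0$,
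\begin{equation}\label{eq:res}
\begin{split}
q_\xi(a,b)&=\kappa\operatorname{Res}_D(v\,ab),\\
q_\xi(\alpha'(x,a),b)+q_\xi(\alpha'(x,b),a)&=\kappa\operatorname{Res}_D(h_xv\,ab),
\end{split}
\end{equation}
where $\operatorname{Res}_D$ is the sum of the residues on $D$. The first formula gives $H^0(K-D)\subseteq Z$.

(ii) If $\alpha'(x,\cdot)$ acts as $\lambda$, then by \eqref{eq:res} the polar part of $(h_x-2\lambda)v$ annihilates all products $ab$. By Noether's theorem and Serre duality, it is the polar part of a global section of $T_C(D)$. But $\deg D<2g-2$ because $\dim Z\geq2$, so it is zero. Thus $h_x=2\lambda$ on $D$. For $x\in Z_0$ we have $\lambda=0$, so $Z_0\subseteq H^0(K-2D)$.

If $2D\sim K$, then $h^0(K-2D)=1<\dim Z$. Otherwise Clifford's theorem for a non-hyperelliptic curve gives $h^0(2D)\le\deg D$. By Riemann--Roch,
\[
h^0(K-D)-h^0(K-2D)=h^0(D)+\deg D-h^0(2D)\ge h^0(D)\ge1 .
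\]

(iii) If $2D\sim K$ then $\dim Z_0=1$. Otherwise the last display gives $h^0(D)=1$, which means that $W\to H^0(K|_D)$ is surjective. The pairing $\operatorname{Res}_D(v\,ab)$ is perfect on $H^0(K|_D)$, and the assertion follows from \eqref{eq:res}.

(iv) Since $\dim Z\ge2$, the $s_x$ with $x\in Z$ form the only complement to $\C\,dt$ in $H^0(\Omega)$ on which the wedge product vanishes. This complement is the unique solution of a holomorphic family of linear equations. So over a smaller disc it varies holomorphically, and the bundles $L$ form a line subbundle of $\Omega^1_X$. Shrinking again, $D$ has the stated form. A section $y$ of $Z$ lifts to a section $\tilde y$ of this subbundle, and $d\tilde y=dt\wedge\nabla_ty$. Take coordinates $(z,t)$ with $p=\{z=0\}$, and write $m=m_p$. Then
\[
\tilde y=z^{k-m}f_1\,(dt+z^mf_2\,dz),
\]
with $f_1,f_2$ not divisible by $z$. If $k>m$, then $d\tilde y$ has order exactly $k-m-1$ along $p$.

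(v) If $x$ is flat then $d\tilde x=0$. If also $x\neq0$, then (iv) shows that $x$ has order exactly $m_p$ along each $p$. The remaining assertions hold because $\tilde x$ is a section of $L$, and $L=\mathcal O\,dt$ along $D$.
\end{proof}

\begin{lemma}\label{lem:four}
Over a submanifold of the non-hyperelliptic locus, let $H_\R=H_A\oplus H_B$ be an orthogonal decomposition of variations of Hodge structure, with $H_A$ of rank $4$. Write $W=W_A\oplus W_B$, and let $\pi$ be the projector onto $W_A$. There is no holomorphic subbundle $T$ of the tangent bundle, of rank at least $3$, such that each $\xi\in T$ has a derivative
\[
\alpha(a,b)=u(a)\pi b-u(b)\pi a
\]
with $u\in(W/W_B)^*$ depending linearly on $\xi$.
\end{lemma}

\begin{proof}
Suppose that $T$ exists, and write $q_\xi=q_A\oplus q_B$.

First assume that $\xi\mapsto q_A$ is nowhere injective. We work along an integral curve of a non-zero vector field in $T$ with $q_A=0$. Lemma \ref{lem:key} applies with $Z_0=Z\cap\ker u$. By (i) and (ii), $u\ne0$ and $\pi$ is a scalar on $Z_0$. As $Z_0$ meets $W_A$, it follows that $Z=W_A$ and $c=u$ on $Z$. So $\alpha'(x,\cdot)$ acts on $W/Z$ as $-u(x)$, and
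\begin{equation}\label{eq:velocity}
h_x=-2u(x)\qquad(x\in W_A).
\end{equation}

We now argue as in the theorem of Castelnuovo and de Franchis. Let $x,x'$ be a flat basis of $W_A$. By (v), the meromorphic functions $\phi=\tilde x'/\tilde x$ and $\psi=d\phi/\tilde x$ are defined and satisfy $d\phi\wedge\tilde x=d\psi\wedge\tilde x=0$. So $(\phi,\psi)$ has rank one, and maps all of $X$ into the image of a single fibre. After shrinking the disc we get a map $f\colon X\to\Gamma$ to the normalisation of that image. The forms $\tilde x=d\phi/\psi$ and $\tilde x'=\phi\,\tilde x$ are pulled back from $\Gamma$. Conversely, the pullback of any holomorphic form on $\Gamma$ is flat, so lies in $Z$. Hence $\Gamma$ has genus $2$ and $W_A=H^0(K_\Gamma)$.

For a point $p(t)$ of $D$, put $b(t)=f(p(t))$. By (v) and \eqref{eq:velocity}, the functional $x\mapsto x(\dot b)$ on $H^0(K_\Gamma)$ equals $-2u$. It is thus non-zero and independent of $p$. So any two of the paths $b(t)$ either agree or are exchanged by the hyperelliptic involution of $\Gamma$. The second alternative would change the sign of the functional. Thus $D$ lies in one fibre of $f\colon C\to\Gamma$. It is also contained in the ramification divisor, which is the base divisor of $W_A$. If $f$ has degree $\delta$ on $C$, then $\deg D\le\delta-1$, and $g\ge\delta+2$ by Riemann--Hurwitz. But $h^0(K-D)=2$ gives $\deg D\ge g-2$, a contradiction.

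So after shrinking we may assume that $\xi\mapsto q_A$ is an isomorphism from $T$ to $\operatorname{Sym}^2W_A^*$. We work along an integral curve of a non-zero vector field in $T$ with $\det q_A=\det q_B=0$. Then $q_A$ has rank one, and $Z=\C x\oplus Z_0$ with $x\in W_A$ and $0\ne Z_0\subseteq W_B$. Lemma \ref{lem:key} applies with $c=0$. The operator $\alpha(x,\cdot)$ acts on $W/Z$ as $u(x)\pi$, and $u(x)\neq0$ by (i) and (ii).

By \eqref{eq:quadratic}, the form $u(x)q_A$ on $W$ factors through the multiplication map to $H^0(2K)$. The same argument applies to all nearby $\xi$ in the same fibre of $T$ for which $q_A$ has rank one. These $q_A$ span $\operatorname{Sym}^2W_A^*$. Therefore
\begin{equation}\label{eq:line}
ab=a'b'\text{ in }H^0(2K)\quad\Longrightarrow\quad\pi(a)\pi(b)=\pi(a')\pi(b')\text{ in }\operatorname{Sym}^2W_A .
\end{equation}

If $2D\sim K$, take $y\ne0$ in $Z_0$. Its divisor is $2D$, so $x^2/y\in W$. Applying \eqref{eq:line} to $x\cdot x=y\cdot(x^2/y)$ gives $x=0$, which is absurd. So by (iii), $W/Z=H^0(K|_D)$, and multiplication by $h_x/(2u(x))$ is a projector of rank one on this space. It follows that $D=p+D'$ with $p\notin D'$, and that $h_x$ vanishes on $D'$. Hence $Z\subseteq H^0(K-p-2D')$.

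Put $z=\dim Z$. Since $\deg D=g-z$, Riemann--Roch gives $h^0(p+2D')\ge g-z$. For a function $\phi\in H^0(p+2D')$ and $y\in Z_0$, the relation $(\phi y)x=(\phi x)y$ and \eqref{eq:line} show that $\phi y\in W_B$. Counting orders of vanishing at a point, the products $\phi y$ span a space of dimension at least $(g-z)+(z-1)-1=g-2$. So they span $W_B$. Let $k\ge2$ be the least order at $p$ of an element of $Z_0$. Then every element of $W_B$ has order at least $k-1$ at $p$. But if $y$ is a section of $Z_0$ of order $k$ along $p$, then $\nabla_ty$ lies in $W_B$ and has order $k-2$ by (iv). This is a contradiction.
\end{proof}

\section{Consequences for torsion cycles}\label{sec:arith}

Fix a model of $\M$ over a number field. For a closed point $s$, \'etale cohomology gives an action of the absolute Galois group of its residue field on $V_{\Z,s}\otimes\Q/\Z$. We first reduce Theorem \ref{thm:main} to a statement about $\nu$. A finer integral comparison of $\Cer$ with $\Delta$ is made in \cite{LMPRT}; we include a proof of the little we need.

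\begin{lemma}\label{lem:orders}
There is an integer $N_g\geq1$ with the following property. Suppose that $\Cer(C,o)$ is torsion at a closed point $s$ of $\M$. Then $\nu(s)$ is a Galois-invariant element of $V_{\Z,s}\otimes\Q/\Z$. If it has order $n$, then $N_gn$ kills both $\Cer(C,o)$ and $\Delta(C,o)$.
\end{lemma}

\begin{proof}
For a smooth projective variety, Bloch's map $\CH^r_{\mathrm{tors}}\to H^{2r-1}(\Q/\Z(r))$ is Galois-equivariant. It agrees with the Abel--Jacobi map on homologically trivial torsion cycles \cite{Blo79}, and it is injective for $r=2$ \cite{CSS83}. This gives the first assertion, and shows that $\Delta(C,o)$ has the same order as its Abel--Jacobi image. Up to a torsion section over $\M$, that image is primitive and is three times the image of $\Cer(C,o)$; see \cite{CvG93} and \cite[\S3]{GZ24}. So the order $n_1$ of $\Delta(C,o)$ divides a fixed multiple of $n$.

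Let $\Delta^k\in\CH_1(C^k)$ be the image of $[C]$ under the correspondence $x\mapsto(x-o)^{\times k}$, so that $\Delta^3=\Delta(C,o)$. Write $\delta$ for this correspondence when $k=2$, and put $z=\delta_*o$. Then
\[
z=\mathrm{pr}_{23*}(\Delta^3\cdot\mathrm{pr}_1^*o),\qquad
\Delta^{k+1}=(\mathrm{id}\times\delta)_*\Delta^k+\Delta^{k-1}\times z .
\]
So $n_1$ kills $z$ and all $\Delta^k$ with $k\ge3$. Let $\gamma$ and $\epsilon$ be the images of $[C]$ and $o$ in $\CH_*(J)$. Under the sum maps to $J$, the cycles $z$ and $\Delta^k$ become
\[
[2]_*\epsilon-\epsilon*\epsilon\qquad\text{and}\qquad\sum_{j=1}^k\binom kj(-\epsilon)^{*(k-j)}*[j]_*\gamma ,
\]
where $*$ is the Pontryagin product. In the ring generated by all $[m]_*\gamma$ and $[m]_*\epsilon$, let $I$ be the ideal generated by these classes for $k\ge3$ and their images under all $[m]_*$. Then $n_1I=0$.

We show that $\Cer(C,o)\in I\otimes\Q$, using Beauville's decomposition \cite{Bea86}. Write $\epsilon=\sum\epsilon_j$ with $[m]_*\epsilon_j=m^j\epsilon_j$. Here $\epsilon_0=[0]$, and $\epsilon_1=0$ because $\epsilon$ sums to zero in $J$. The part of degree $j\geq2$ of the first class is $(2^j-2)\epsilon_j$ plus products of lower $\epsilon_i$ with $i\geq2$. By induction $\epsilon\equiv[0]$ modulo $I\otimes\Q$. The other classes are then congruent to the finite differences of order at least $3$ of the polynomial $m\mapsto[m]_*\gamma$. This polynomial is divisible by $m^2$, so it is congruent to $m^2\gamma$. In particular $[-1]_*\gamma\equiv\gamma$.

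Apply this at the geometric generic point of $\M$ and clear denominators. The resulting identity in the integral Chow group specialises to every point of $\M$. So a fixed multiple of $\Cer(C,o)$ always lies in $I$.
\end{proof}

The next proof adapts the reduction argument of \cite[\S3]{Hol16}. A lisse sheaf takes the place of the group scheme, and purity takes the place of a count of points.

\begin{lemma}\label{lem:reduction}
Let $S$ be a smooth geometrically connected quasi-projective variety over a number field $k$, with a map to $\M$, and put $\Lambda=\Vf\cap V_\Z$. For each $d$ there is a positive integer which kills the Galois invariants of $\Lambda_s\otimes\Q/\Z$ for all closed points $s\in S$ of degree at most $d$ over $\Q$.
\end{lemma}

\begin{proof}
Let $\bar S$ be a smooth projective compactification with normal crossings boundary. For each prime $\ell$, the lattice $\Lambda_\ell=\Lambda\otimes\Z_\ell$ consists of the invariants in $V_\Z\otimes\Z_\ell$ of the kernel of $\pi_1(S)\to\pi_1(\bar S)$. So it is a lisse subsheaf, and it extends to $\bar S$. Choose a smooth projective model $\bar{\mathcal S}$ over some $\mathcal O_k[1/N]$, with $3\mid N$, such that the family of curves extends over a fibrewise dense open subscheme. By purity of the branch locus, $\Lambda_\ell$ is lisse on $\bar{\mathcal S}[1/\ell]$.

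Fix a prime $p\nmid N$ and let $\ell\ne p$ vary. On the fibres above $p$, the sheaf $\Lambda_\ell$ is pure of weight $-1$ on a dense open set, and hence everywhere \cite[1.8.10]{Del80}. Let $x$ be a closed point above $p$. Choose one closed point of $S$ specialising to $x$. The corresponding jacobian is semistable there, so the characteristic polynomial of a Frobenius lift on its Tate module is rational and independent of $\ell$ \cite[IX, 4.3]{SGA7}. Therefore, for each $f\geq1$, the eigenvalues of $\mathrm{Frob}_x^f$ on $\Lambda_\ell$ are among the roots of a non-zero polynomial $P_{x,f}\in\Z[T]$ which is independent of $\ell$. They differ from $1$ by purity, so we can arrange $P_{x,f}(1)\ne0$. The invariants of $\mathrm{Frob}_x^f$ in $\Lambda_\ell\otimes\Q_\ell/\Z_\ell$ are killed by $P_{x,f}(1)^{\operatorname{rk}\Lambda}$.

Since $\bar{\mathcal S}$ is proper, a point $s$ of degree at most $d$ specialises at any place above $p$ to some such $x$. Frobenius at that place acts as $\mathrm{Frob}_x^f$, where $f\cdot[\kappa(x):\mathbb F_p]\le d$. There are only finitely many such pairs $(x,f)$. This bounds the exponent of the invariants away from $p$, and a second choice of $p$ bounds the rest.
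\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The class $o$ and a level structure can be defined over an extension of degree bounded in terms of $g$, and there are finitely many components $\M$. By Lemma \ref{lem:orders}, it is therefore enough to bound the order of $\nu(s)$ at the points $s\in\M(\bar\Q)$ of bounded degree where the Ceresa cycle is torsion.

Let $\mathcal D\subseteq\M(\C)$ be the union of the positive-dimensional analytic germs on which $\nu$ is locally constant. Gao and Zhang \cite[Theorem 1.1, Corollary 1.2, Remark 1.3]{GZ24} prove that $\mathcal D$ is Zariski closed and defined over $\bar\Q$. They also prove that outside $\mathcal D$ there are only finitely many points of bounded degree at which the Beilinson--Bloch height of $\Delta(C,o)$ is bounded above by a given constant. A torsion cycle has height zero, so we need only consider points of $\mathcal D$.

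Take an irreducible component of $\mathcal D$. Let $S$ be a connected finite \'etale cover of a resolution of it, chosen so that the algebraic monodromy group is connected, and defined over a number field. The map from $S$ to the component is surjective. By noetherian induction, points of bounded degree lift to points of bounded degree. A germ as above through a general point of the component lies in that component, so $r(\nu)<\dim S$. By Theorem \ref{thm:structure}, $\nu$ is torsion modulo $\Vf+\Vell$.

Each $H_1(E,\Q)$ is an irreducible variation. So we can choose finitely many pairs $(E_j,e_j)$ such that the maps $u\mapsto u\wedge e_j$ give an isomorphism
\[
\Vf\oplus\bigoplus_jH_1(E_j,\Q)\ \xrightarrow{\ \sim\ }\ \Vf+\Vell .
\]
After a fixed finite extension of the ground field, the $E_j$ and $e_j$ are defined over it, and this map is compatible with the Galois actions. Thus a fixed positive multiple of $\nu(s)$ is the image of a Galois-invariant element of
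\[
(\Lambda_s\otimes\Q/\Z)\oplus\bigoplus_jE_{j,s}(\bar\Q)_{\mathrm{tors}} .
\]
Its first component has bounded order by Lemma \ref{lem:reduction}. The others are rational torsion points on elliptic curves over number fields of bounded degree, so they have bounded order by Merel's theorem \cite{Mer96}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
By Theorem \ref{thm:main}, the points in question lie in the zero locus of a fixed positive multiple of $\nu$. This locus is Zariski closed \cite{BP13}, and it is not all of $S$.
\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{enumerate}
\item On the hyperelliptic locus, and on the families of \cite{QZ} and \cite{Two26}, the normal function is torsion. Lemma \ref{lem:orders} alone then bounds the orders, independently of $d$.
\item On the surface of Picard curves, $\nu$ is up to isogeny a non-constant section of an isotrivial elliptic scheme \cite{LS24}. After a finite cover it is therefore torsion modulo $\Vf$, and Lemma \ref{lem:reduction} recovers the boundedness theorem of Laga and Shnidman. The orders on this surface are unbounded over $\bar\Q$, so $B(g,d)$ must depend on $d$.
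\item The normalisation $(2g-2)o=K$ matters. Let $C$ be hyperelliptic, and translate $o$ by a torsion point $P$ of $J$. The Ceresa cycle remains torsion, and the imprimitive part of its Abel--Jacobi image is a fixed non-zero multiple of $P$. A version of Theorem \ref{thm:main} for arbitrary rational classes of degree one would thus contain the uniform boundedness conjecture for hyperelliptic jacobians, about which we prove nothing.
\end{enumerate}

\end{document}
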